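\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\gp}{gp}
\DeclareMathOperator{\rk}{rk}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}

\begin{document}

\title[Mobility of complete intersection classes]{Mobility of complete intersection classes in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mobility of $B^{n-k}$ equals $B^n$ for every nef divisor class $B$ on a complex projective variety of dimension $n$ and every $0<k<n$, answering a question of Lehmann. Thus, among $k$-cycles of given large degree, complete intersections pass through asymptotically the largest number of general points. The upper bound is explicit, and on projective space its first two terms are sharp. The main step is an estimate for the sections of a semistable sheaf on a subvariety in terms of the minimal slope of the normal sheaf, obtained by reduction modulo $p$.
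\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper concerns the number of general points that an algebraic cycle of given degree can pass through. Let $X$ be a complex projective variety of dimension $n$, and let $\alpha$ be the numerical class of a $k$-cycle, where $0<k<n$. The \emph{mobility count} $\mc(\alpha)$ is the largest $r$ such that $r$ general points of $X$ lie on an effective cycle of class $\alpha$. Following a suggestion of Debarre, Ein, Lazarsfeld and Voisin \cite{DELV}, Lehmann \cite{Leh} defined the \emph{mobility}
$$
\mob(\alpha):=\limsup_{m\to+\infty}\frac{\mc(m\alpha)}{m^{n/(n-k)}/n!}.
$$
For divisors on a smooth variety this is the usual volume. Since the volume of an ample divisor is an intersection number, one is led to the following question \cite[Question 1.10 and Section 6]{Leh}: \emph{is $\mob(H^{n-k})=H^n$ for every ample divisor $H$?}

The inequality $\geq$ is given by complete intersections. The problem is to show that no other cycles, however singular, do better. For curves in $\mathbb{P}^3$ this is the asymptotic form of a conjecture of Perrin \cite{Per}, and for curves on a smooth variety it is \cite[Conjecture 1.4]{LX19}. We answer the question for all $k$ and $n$:

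\begin{thmx}\label{A}
Let $X$ be a complex projective variety of dimension $n$, let $0<k<n$, and let $B$ be a nef $\mathbb{R}$-Cartier divisor class on $X$.
\begin{enumerate}
\item We have $\mob(B^{n-k})=B^n$.
\item Every pseudoeffective class $\alpha\in N_k(X)$ satisfies
$$
(B^k\cdot\alpha)^n\geq \mob(\alpha)^{n-k}\,(B^n)^k.
$$
\end{enumerate}
\end{thmx}

\noindent Part (2) is a Khovanskii--Teissier inequality for cycles of arbitrary dimension. It allows us to compare the mobility with Lehmann's intersection theoretic volume $\hvol$, recalled in Section \ref{notation}.

\begin{cor}\label{cor main}
Let $\alpha=B^{n-k}+\gamma$, where $B$ is big and nef, $\gamma\in N_k(X)$ is pseudoeffective and $B^k\cdot\gamma=0$. Then $\mob(\alpha)=\hvol(\alpha)=B^n$. In particular, $\mob=\hvol$ on all pseudoeffective curve classes.
\end{cor}

\noindent The closest earlier results are those of Lehmann, Xiao and Lehmann--Xiao. Upper bounds for the mobility count with the correct exponent, but with a larger constant, were obtained in \cite{Leh}. For curve classes on smooth varieties the equality $\mob=\hvol$ was conjectured in \cite{Xia}, and it is shown in \cite[Theorem 1.3]{LX19} that $\hvol\leq\mob\leq n!\,\hvol$. The analogue of Theorem \ref{A}\,(1) for the \emph{weighted} mobility, in which points are counted with multiplicities, is proved in \cite{Leh} by means of Seshadri constants. The weighted mobility is however normalised without the factor $n!$, and it is this factor that has to be recovered here.

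The use of the normal bundle in such problems goes back to \cite{Per}. It is also the basis of the solution of the interpolation problem for Brill--Noether curves \cite{LV}, where the number of points grows only linearly with the degree.

\begin{rem}
Lehmann asks more generally whether $\mob=\hvol$ on the whole pseudoeffective cone, while noting that $\hvol$ may have to be modified when $1<k<n-1$. In that range we do not decide this for classes other than those of Corollary \ref{cor main}. We also make no claim over fields of positive characteristic.
\end{rem}

\subsection{Sections and the normal sheaf}
Throughout the paper we write
$$
c:=n-k,\qquad \rho:=\frac{n+1}{2},\qquad x_+:=\max(x,0).
$$
Suppose that $X$ is smooth and $H$ is very ample. Let $V\subset X$ be a subvariety of dimension $k$ and degree $d:=H^k\cdot V$, with normalisation $Y$. The normal bundle of $V$ extends to a reflexive sheaf $N$ of rank $c$ on $Y$, see Section \ref{normal sheaf}. We normalise slopes on $Y$ so that the pullback of $H$ has slope $1$.

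\begin{thmx}\label{B}
In the above situation, let $\lambda:=\mu_{\min}(N)$.
\begin{enumerate}
\item If $\lambda>0$, then $\lambda^cH^n\leq d$.
\item Every semistable reflexive sheaf $E$ of slope $e$ on $Y$ satisfies
$$
\frac{h^0(Y,E)}{\rk E}\leq\frac{d}{k!}\int_{[0,1]^c}\bigl(e+\rho-\lambda(t_1+\dots+t_c)\bigr)_+^k\,dt.
$$
\end{enumerate}
\end{thmx}

\noindent Part (1) follows by counting sections on the infinitesimal neighbourhoods of $V$, a classical method, cf. \cite{Har, Bos, BM}. Part (2) is the heart of the paper. It should be compared with estimates of Le Potier--Simpson type \cite[Section 3.3]{HL}, whose leading term is $de^k/k!$. When $e=\lambda$ is large, part (2) replaces this term by $de^k/n!$.

The reason for the gain is as follows. If $V$ is a complete intersection of hypersurfaces of degree $s$ in $\mathbb{P}^n$, then $\mathcal{O}_V(s)$ has only about $s^n/n!$ sections, because they extend to the ambient space. A general $E$ does not extend off $V$. In characteristic $p$, however, its Frobenius pullback extends, together with many sections, to a neighbourhood of thickness $p$ in each normal direction. Counting sections on this neighbourhood is an $n$-dimensional problem as $p\to+\infty$.

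The filtration by truncated symmetric powers that we use for this count is the canonical filtration studied in \cite{Sun, KS}. For other inequalities derived from the sections of Frobenius pullbacks, see \cite{Lan, HSun}.

\subsection{An explicit bound for cycles through general points}
Let $\gp(d)$ be the largest number of general points of $X$ lying on an effective $k$-cycle of degree at most $d$, see Definition \ref{def gp}. Applying Theorem \ref{B} to the last Harder--Narasimhan quotient of $N$ gives the following quantitative form of Theorem \ref{A}.

\begin{thmx}\label{C}
Let $X$ be a smooth complex projective variety of dimension $n$, let $H$ be very ample and let $0<k<n$. For $d>0$ set $s:=(d/H^n)^{1/c}$. Then
$$
\gp(d)\leq\max\left\{\frac{\rho^k}{k!}\,d,\ \frac{H^n}{n!}(s+\rho)^n\right\}.
$$
If $s\geq\rho$, then $(s+\rho)^n$ can be replaced by $(s+\rho)^n-c\rho^n$.
\end{thmx}

\noindent On $\mathbb{P}^n$ it follows that $\gp(s^c)=\binom{s+n}{n}+O(s^{n-2})$ for integers $s\to+\infty$. For curves of degree $d\geq4$ in $\mathbb{P}^3$ the bound reads $2d+(\sqrt d-2)^3/6$, see Section \ref{sharpness}.

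\subsection{Structure of the paper}
Section \ref{Preliminaries} fixes notation and gives a bound for sections of vector bundles which is uniform in the characteristic. In Section \ref{general points} we pass from cycles through general points to sections of the normal sheaf of a single subvariety. Section \ref{proof B} introduces Frobenius jets along a subvariety and proves Theorem \ref{B}. In Section \ref{proof A} we deduce Theorem \ref{C} and then Theorem \ref{A}, and we examine how sharp the bound is.

\medskip

\section{Preliminaries}\label{Preliminaries}

\subsection{Notation and basic definitions}\label{notation}
Varieties and subvarieties are integral. They are defined over $\mathbb{C}$ unless another field is specified. We write $N_k(X)$ for the real vector space of numerical classes of $k$-cycles on a projective variety $X$. The \emph{pseudoeffective} cone is the closed cone generated by effective cycles, and the classes in its interior are called \emph{big}.

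For a big class $\alpha$, the number $\hvol(\alpha)$ is the supremum of $A^n$ over all birational morphisms $\sigma:X'\to X$ of projective varieties and all big and nef classes $A$ on $X'$ such that $\alpha-\sigma_*A^{c}$ is pseudoeffective. For other classes it is zero. We use the following facts.

\begin{thm}[\cite{Leh}]\label{Lehmann}
The mobility extends to a continuous function on $N_k(X)$, homogeneous of degree $n/c$, which is positive precisely on big classes. Moreover, $\hvol\leq\mob$.
\end{thm}

Let $Y$ be a normal projective variety of dimension $k$ with an ample line bundle $L$. The \emph{slope} of a torsion free sheaf $E\neq0$ on $Y$ is
$$
\mu(E):=\frac{c_1(E)\cdot L^{k-1}}{(\rk E)\,L^k}.
$$
Semistability always refers to this slope, and $\mu_{\min}(E)$ is the slope of the last quotient of the Harder--Narasimhan filtration. An open set $U\subset Y$ is \emph{large} if it is smooth and its complement has codimension at least two. For $E$ reflexive we then have $H^0(Y,E)=H^0(U,E)$.

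\subsection{The normal sheaf}\label{normal sheaf}
Let $X$ be smooth and projective, $H$ very ample, and $V\subset X$ a subvariety of dimension $k$ and degree $d$. Let $f:Y\to X$ be the map from the normalisation of $V$. The line bundle $L:=f^*\mathcal{O}_X(H)$ is ample and globally generated, and $L^k=d$.

On the smooth locus of $Y$, the image of $f^*\Omega_X\to\Omega_Y$ is torsion free of rank $k$. It is therefore locally free on some large open set $U$, and
$$
N^*:=\ker\left(f^*\Omega_X|_U\to\Omega_U\right)
$$
is a subbundle of rank $c$ of $f^*\Omega_X|_U$. The \emph{normal sheaf} $N$ is the reflexive extension to $Y$ of its dual. On $U$ it is a quotient of $f^*T_X$, and $df(T_U)$ maps to zero in it. We freely replace $U$ by smaller large open sets.

\subsection{Test curves and weights}
Semistability need not be preserved by Frobenius pullback. We therefore record slopes by means of flags of subbundles, which are preserved.

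\begin{mydef}
Let $U$ be a smooth variety of dimension $k$ over an algebraically closed field, $L$ a line bundle on $U$, and $b,d$ positive integers. A \emph{test curve of type $(b,d)$} consists of
\begin{itemize}
\item a smooth irreducible projective curve $C\subset U$, with conormal bundle $(L^{-b}|_C)^{\oplus(k-1)}$ and with $\deg L|_C=b^{k-1}d$;
\item a finite surjective morphism $\pi:C'\to C$ from a smooth irreducible projective curve.
\end{itemize}
A vector bundle $G$ on $U$ \emph{has weights} $w_1,\dots,w_q$ if $\pi^*(G|_C)$ has a filtration by subbundles whose successive quotients are line bundles $M_1,\dots,M_q$ with $\deg M_i=w_i\deg\pi^*(L|_C)$.
\end{mydef}

\noindent When $k=1$ we have $C=U$. The weights depend on the filtration, which will always be fixed. They change sign under duality and add under tensor products. The weights of $S^iG$ are the sums $\sum_l m_lw_l$ with $m\in\mathbb{N}^q$ and $|m|=i$.

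\begin{lem}\label{section bound}
Suppose that $G$ has weights $w_1,\dots,w_q$ along a test curve of type $(b,d)$, and let $w:=\max_i(w_i)_+$. Then
$$
h^0(U,G)\leq\frac{d}{k!}\sum_{i=1}^q(w_i)_+^k+A\,q\,(1+w)^{k-1},
$$
where $A$ depends only on $b$, $d$ and $k$. If all the $w_i$ are negative, then $h^0(U,G)=0$.
\end{lem}

\begin{proof}
A nonzero section of $G$ vanishes to finite order along $C$. Filtering by this order and using the form of the conormal bundle, we get
\begin{equation}\label{slice}
h^0(U,G)\leq\sum_{J\in\mathbb{N}^{k-1}}h^0\bigl(C,G\otimes L^{-b|J|}\bigr).
\end{equation}
For an integer $\ell\geq0$, let $G_\ell\subset(G\otimes L^{-\ell})|_C$ be the subsheaf generated by the global sections. It contains a trivial subsheaf of the same rank. Hence $\deg G_\ell\geq0$ and $h^0(C,G_\ell)\leq\deg G_\ell+q$.

The induced filtration of $\pi^*G_\ell$ has quotients which are subsheaves of the line bundles $M_i\otimes\pi^*L^{-\ell}$. It follows that $G_\ell=0$ if $\ell>\max_iw_i$, and that in all cases
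$$
h^0(C,G\otimes L^{-\ell})\leq b^{k-1}d\sum_i(w_i-\ell)_++q.
$$
In particular, at most $(1+w)^{k-1}$ terms of \eqref{slice} are nonzero, and none is if all the weights are negative. Comparing the term of index $J$ with an integral over $J+[0,1]^{k-1}$ gives
$$
\sum_{J}(w_i-b|J|)_+\leq\int_{\mathbb{R}_+^{k-1}}\bigl((w_i)_++b(k-1)-b|y|\bigr)_+dy=\frac{\bigl((w_i)_++b(k-1)\bigr)^k}{k!\,b^{k-1}},
$$
where $|y|:=\sum_jy_j$. Expanding the $k$-th power concludes the proof.
\end{proof}

\noindent Over $\mathbb{C}$, weights can be made to approximate slopes. We start with the case of curves, where $\mu^C$ denotes the degree divided by the rank.

\begin{lem}\label{flags}
Let $G$ be a vector bundle on a smooth complex projective curve $C$ and let $\varepsilon>0$. There is a finite cover $\pi:C'\to C$, with $C'$ smooth, such that $\pi^*G$ is filtered by subbundles with line bundle quotients $M_i$ satisfying
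$$
\deg M_i\geq(\deg\pi)\bigl(\mu^C_{\min}(G)-\varepsilon\bigr).
$$
If $G$ is semistable, one can moreover arrange that $\deg M_i\leq(\deg\pi)(\mu^C(G)+\varepsilon)$.
\end{lem}

\begin{proof}
Let $q:=\rk G$ and $\mu:=\mu^C(G)$. We may assume $q\geq2$. Let $P\to C$ be the bundle of lines in $G$, with fibre class $\Gamma$ and with $\xi:=c_1(\mathcal{O}_P(1))$. Then
$$
\bigl(\xi+(\mu-\varepsilon)\Gamma\bigr)^q=-\deg G+q(\mu-\varepsilon)<0.
$$
By Kleiman's theorem this class is not nef. It is thus negative on some irreducible curve, which cannot lie in a fibre. The normalisation of that curve is a finite cover $\pi_1$ of $C$, on which $\mathcal{O}_P(-1)$ gives a line subbundle $M_1\subset\pi_1^*G$ with $\deg M_1>(\deg\pi_1)(\mu-\varepsilon)$.

In characteristic zero, semistability is preserved by finite pullback. So the minimal slope of $\pi_1^*G/M_1$ is at least $(\deg\pi_1)\mu^C_{\min}(G)$, and the first assertion follows by induction on $q$. For the second, apply the first with $\varepsilon/q$ and use $\sum_i\deg M_i=(\deg\pi)q\mu$.
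\end{proof}

\begin{prop}\label{test curves exist}
In the situation of Section \ref{normal sheaf}, let $\lambda:=\mu_{\min}(N)$. Let $E$ be a semistable reflexive sheaf of slope $e$ on $Y$, locally free on $U$, and let $\varepsilon>0$. Then, for some $b$, there is a test curve of type $(b,d)$ in $U$ along which $N^*$ has weights at most $-\lambda+\varepsilon$ and $E$ has weights at most $e+\varepsilon$.
\end{prop}

\begin{proof}
Shrink $U$ so that the Harder--Narasimhan quotients of $N$ are locally free on it. If $k=1$, let $C:=Y$. Otherwise we use Flenner's theorem (\cite{Fle}, \cite[Theorem 7.1.1]{HL}): on a normal polarised projective variety in characteristic zero, a semistable torsion free sheaf restricts to a semistable bundle on a general complete intersection curve of $k-1$ members of $|bL|$, for $b$ sufficiently large and divisible. A general such curve $C$ is smooth, irreducible and contained in $U$.

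We apply this to $E$ and to the Harder--Narasimhan quotients of $N$. Then $E|_C$ is semistable with $\mu^C(E|_C)=e\deg L|_C$, and $\mu^C_{\min}(N|_C)=\lambda\deg L|_C$. Now apply Lemma \ref{flags} to $N|_C$, and then to the pullback of $E|_C$ to the resulting cover.
\end{proof}

\subsection{A convexity property}
The following is a form of the base point free pencil trick.

\begin{lem}\label{convexity}
In the situation of Section \ref{normal sheaf}, every vector bundle $E$ on $U$ satisfies
$$
2h^0(U,E)\leq h^0(U,E\otimes L^j)+h^0(U,E\otimes L^{-j})\qquad\text{for all }j\in\mathbb{Z}.
$$
\end{lem}

\begin{proof}
We may assume $j>0$. Since $L$ is globally generated, $L^j$ has two nonzero sections whose divisors have no common component. Their Koszul complex gives an exact sequence $0\to E\otimes L^{-j}\to E^{\oplus2}\to E\otimes L^j$ on $U$. Take global sections.
\end{proof}

\medskip

\section{Cycles through general points}\label{general points}

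\noindent In this section we show that cycles through many general points produce a semistable sheaf with many sections.

\begin{mydef}\label{def gp}
Let $X$ be a projective variety and $H$ a very ample divisor. We let $\gp(d)=\gp_{X,H}(d)$ be the supremum of the integers $r\geq0$ with the following property: the tuples $(x_1,\dots,x_r)$ contained in the support of an effective $k$-cycle $Z$ with $H^k\cdot Z\leq d$ are Zariski dense in $X^r$.
\end{mydef}

\noindent Clearly $\mc(\alpha)\leq\gp(H^k\cdot\alpha)$ for every effective class $\alpha$.

\subsection{Complete intersections}
We first recall the known lower bound, cf. \cite[Section 6]{Leh}.

\begin{lem}\label{lower bound}
For every integer $s\geq1$ we have $\mc(s^cH^c)\geq h^0(X,sH)-c$.
\end{lem}

\begin{proof}
Embed $X$ in $\mathbb{P}^M$ by the complete linear system $|sH|$, and let $r:=M+1-c$. A general hyperplane section of a nondegenerate variety of dimension at least two is irreducible and spans the hyperplane \cite[Proposition 18.10]{Harris}. Since $k\geq1$, we may apply this $c$ times. Thus a general linear subspace of codimension $c$ is spanned by $r$ points of $X$.

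The rational map from $X^r$ to the Grassmannian which sends a tuple to its span is therefore dominant. Hence the span of $r$ general points meets $X$ properly. The intersection is an effective cycle of class $s^cH^c$ containing these points.
\end{proof}

\subsection{Reduction to subvarieties}
For the rest of this section $X$ is smooth. We call a pair $(d,r)$ of positive integers \emph{admissible} if the tuples contained in a $k$-dimensional subvariety of degree $d$ are Zariski dense in $X^r$.

\begin{lem}\label{components}
Suppose that $r\geq1$ has the property in Definition \ref{def gp}. Then there are admissible pairs $(d_i,r_i)$ with $\sum_ir_i=r$ and $\sum_id_i\leq d$.
\end{lem}

\begin{proof}
Given a tuple on a cycle $Z$ of degree at most $d$, choose for each point a component of $Z$ containing it. This defines a partition of $\{1,\dots,r\}$, whose blocks are labelled by the degrees $d_i$ of the chosen components. There are finitely many such labelled partitions. As $X^r$ is irreducible, one of them occurs for a dense set of tuples. Let $r_i$ be the sizes of its blocks, and project to the corresponding factors $X^{r_i}$.
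\end{proof}

\subsection{Sections of the normal sheaf}

\begin{prop}\label{interpolation}
Let $(d,r)$ be admissible. Then there is a $k$-dimensional subvariety $V\subset X$ of degree $d$, with normalisation $Y$ and normal sheaf $N$, such that $\lambda:=\mu_{\min}(N)\geq0$ and
$$
r\leq\frac{h^0(Y,Q)}{\rk Q}
$$
for some semistable reflexive sheaf $Q$ of slope $\lambda$ on $Y$.
\end{prop}

\begin{proof}
The subvarieties of dimension $k$ and degree $d$ form a bounded family. They are thus the fibres of finitely many flat families $\mathcal{V}\subset W\times X$, with $W$ a variety and with all fibres integral. For one of these families, the $r$-fold fibre product $\mathcal{V}^r_W$ dominates $X^r$.

This fibre product is flat over $W$ with integral fibres, so it is irreducible. We may therefore replace $W$ by any dense open subset. Let $\mathcal{Y}\to\mathcal{V}$ be a resolution of singularities, and let $\varphi:\mathcal{Y}\to X$ be the induced map. After shrinking $W$, we may assume that $W$ is smooth, that $\mathcal{Y}\to W$ is smooth, and that each fibre $\mathcal{Y}_w$ is a resolution of $\mathcal{V}_w$.

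The variety $\mathcal{Y}^r_W$ is then smooth and dominates $X^r$. By generic smoothness, the differential of $\mathcal{Y}^r_W\to X^r$ is surjective at some point, lying over $w\in W$ say. By openness it is surjective at a general point $(y_1,\dots,y_r)$ of $\mathcal{Y}_w^r$.

Let $V:=\mathcal{V}_w$. The birational morphism $\mathcal{Y}_w\to Y$ is an isomorphism over a large open set $U$, which we choose as in Section \ref{normal sheaf}. On $U$ the differential of $\varphi$ induces a map
$$
T_wW\otimes\mathcal{O}_U=T_{\mathcal{Y}}|_U/T_U\longrightarrow N|_U,
$$
and hence a linear map $\kappa:T_wW\to H^0(U,N)=H^0(Y,N)$.

A tangent vector to $\mathcal{Y}^r_W$ at $(y_1,\dots,y_r)\in U^r$ is a tuple of vectors $v_i\in T_{y_i}\mathcal{Y}$ with a common image $\tau\in T_wW$. The class of $d\varphi(v_i)$ in the fibre $N(y_i)$ is $\kappa(\tau)(y_i)$. Consequently the evaluation map
$$
H^0(Y,N)\longrightarrow N(y_1)\oplus\dots\oplus N(y_r)
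$$
is surjective for general $y_1,\dots,y_r$.

Let $Q$ be the reflexive hull of the last Harder--Narasimhan quotient of $N$. It is semistable of slope $\lambda$, and $N\to Q$ is surjective at general points. So $H^0(Y,Q)$ surjects onto $\bigoplus_iQ(y_i)$, which gives the inequality. Finally, since $r\geq1$, the sheaf $Q$ is generically generated by its sections. Its determinant thus has a nonzero section, and $\lambda\geq0$.
\end{proof}

\medskip

\section{Frobenius jets along a subvariety}\label{proof B}

\noindent The purpose of this section is to prove Theorem \ref{B}. In both parts we filter a space of sections by order of vanishing and bound the leading terms by Lemma \ref{section bound}.

\subsection{Ordinary jets. Proof of Theorem B\,(1)}
Let $\mathcal{S}_i\subset H^0(X,mH)$ be the space of sections with multiplicity at least $i$ at every point of $V$. The $i$-jet of an element of $\mathcal{S}_i$, pulled back by $f$, is a section of $L^m\otimes S^i(f^*\Omega_X)$. It vanishes precisely for the elements of $\mathcal{S}_{i+1}$.

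Near a smooth point of $V$, an element of $\mathcal{S}_i$ lies in the $i$-th power of the ideal of $V$. Its $i$-jet therefore takes values in the subbundle $L^m\otimes S^iN^*$ at general points, and hence on all of $U$. We obtain
$$
h^0(X,mH)\leq\sum_{i\geq0}h^0(U,L^m\otimes S^iN^*).
$$

Fix $0<\lambda'<\lambda$. By Proposition \ref{test curves exist} there is a test curve along which $N^*$ has weights at most $-\lambda'$. The bundle $L^m\otimes S^iN^*$ has rank $\binom{i+c-1}{c-1}$ and weights at most $m-i\lambda'$. Lemma \ref{section bound} thus gives
\begin{align*}
h^0(X,mH)&\leq\sum_{0\leq i\leq m/\lambda'}\binom{i+c-1}{c-1}\left(\frac{d}{k!}(m-i\lambda')^k+O(m^{k-1})\right)\\
&=d\,m^n\int_0^{1/\lambda'}\frac{x^{c-1}}{(c-1)!}\,\frac{(1-\lambda'x)^k}{k!}\,dx+O(m^{n-1})\\
&=\frac{d}{(\lambda')^{c}}\,\frac{m^n}{n!}+O(m^{n-1}).
\end{align*}
Letting $m\to+\infty$ and then $\lambda'\to\lambda$ yields $\lambda^cH^n\leq d$. \qed

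\subsection{Truncated symmetric powers and Frobenius jets}\label{jets}
In this subsection and the next we work over an algebraically closed field $K$ of odd characteristic $p$. We denote by $F$ the absolute Frobenius morphism.

For a vector bundle $G$ of rank $q$, let $T^\bullet G=\bigoplus_iT^iG$ be the quotient of the symmetric algebra of $G$ by the ideal generated by the $p$-th powers of local sections of $G$. If $y_1,\dots,y_q$ is a local frame, this ideal is $(y_1^p,\dots,y_q^p)$. The monomials $y^m$ with $m\in\{0,\dots,p-1\}^q$ thus form a local frame of $T^\bullet G$. The construction commutes with pullback and takes subbundles to subbundles.

Suppose that $G$ is filtered with line bundle quotients $M_1,\dots,M_q$. Ordering the monomials in an adapted frame lexicographically gives a filtration of $T^iG$ with quotients $\bigotimes_lM_l^{m_l}$, where $0\leq m_l<p$ and $|m|=i$. Similarly, $F^*G$ is filtered with quotients $M_l^p$. Therefore, if $G$ has weights $w_1,\dots,w_q$ along a test curve, then
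\begin{equation}\label{weights}
\begin{aligned}
&F^*G\ \text{ has weights }\ pw_1,\dots,pw_q,\\
&T^\bullet G\ \text{ has weights }\ \textstyle\sum_lm_lw_l,\quad m\in\{0,\dots,p-1\}^q.
\end{aligned}
\end{equation}

Now let $X$ be a smooth variety of dimension $n$ over $K$, and let $I$ be the ideal of the diagonal in $X\times X$. Let $\Delta_p\subset X\times X$ be the subscheme defined by the $p$-th powers of the local sections of $I$. For a line bundle $M$ on $X$, the bundle of \emph{Frobenius jets} is
$$
\mathcal{J}(M):=\mathrm{pr}_{1*}\left(\mathcal{O}_{\Delta_p}\otimes\mathrm{pr}_2^*M\right).
$$
A section $z$ of $M$ defines a section $\mathrm{jet}(z):=\mathrm{pr}_2^*z$ of $\mathcal{J}(M)$.

Let $x_1,\dots,x_n$ be \'etale local coordinates, and set $\xi_l:=\mathrm{pr}_2^*x_l-\mathrm{pr}_1^*x_l$. A local trivialisation of $M$ identifies $\mathcal{J}(M)$ with $\mathcal{O}_X[\xi_1,\dots,\xi_n]/(\xi_1^p,\dots,\xi_n^p)$. In particular, the powers of $I$ filter $\mathcal{J}(M)$ by subbundles, with quotients $M\otimes T^i\Omega_X$.

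For every local function $g$ on $X$ we have $\mathrm{pr}_1^*g^p=\mathrm{pr}_2^*g^p$ on $\Delta_p$. Applying this to the transition functions of a line bundle $M'$ gives a canonical isomorphism
\begin{equation}\label{projection}
(M')^p\otimes\mathcal{J}(M)\simeq\mathcal{J}\bigl((M')^p\otimes M\bigr),
\end{equation}
which is the identity in local trivialisations of $M$ and $M'$.

\subsection{The key inequality}
Let $X$ be as in Section \ref{jets}. We suppose given the following data over $K$:
\begin{itemize}
\item a smooth variety $U$ of dimension $k$ and a morphism $f:U\to X$ whose differential is generically injective;
\item a subbundle $N^*\subset f^*\Omega_X$ of rank $c$ which maps to zero in $\Omega_U$;
\item a divisor $H$ on $X$ and sections $z_0,\dots,z_n$ of $\mathcal{O}_X(H)$ such that, at some point of $f(U)$, the section $z_0$ does not vanish and the functions $x_l:=z_l/z_0$, $1\leq l\leq n$, are \'etale coordinates.
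\end{itemize}
Set $L:=f^*\mathcal{O}_X(H)$ and $a:=\rho(p-1)$, which is an integer since $p$ is odd. Let
$$
\Lambda:=\bigl\{\beta\in\{0,\dots,p-1\}^{n+1}:|\beta|\equiv a \bmod p\bigr\},\qquad j_\beta:=\frac{a-|\beta|}{p}.
$$
Forgetting $\beta_0$ is a bijection from $\Lambda$ to $\{0,\dots,p-1\}^n$.

\begin{prop}\label{key}
For every vector bundle $E$ on $U$ we have
$$
\sum_{\beta\in\Lambda}h^0(U,E\otimes L^{j_\beta})\leq h^0\bigl(U,F^*E\otimes L^a\otimes T^\bullet N^*\bigr).
$$
\end{prop}

\begin{proof}
If $\sigma_\beta$ is a section of $E\otimes L^{j_\beta}$, then $F^*\sigma_\beta$ is a section of $F^*E\otimes L^{pj_\beta}$. Since $pj_\beta+|\beta|=a$, the isomorphism \eqref{projection} allows us to define
\begin{gather*}
\Psi:\bigoplus_{\beta\in\Lambda}H^0(U,E\otimes L^{j_\beta})\longrightarrow H^0\bigl(U,F^*E\otimes f^*\mathcal{J}(\mathcal{O}_X(aH))\bigr),\\
(\sigma_\beta)_\beta\longmapsto\sum_\beta F^*\sigma_\beta\otimes f^*\mathrm{jet}(z^\beta).
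\end{gather*}
This map is additive and satisfies $\Psi(t\sigma)=t^p\Psi(\sigma)$ for $t\in K$.

We describe $\Psi$ over the function field $\mathbb{K}$ of $U$. Trivialise $\mathcal{O}_X(H)$ by $z_0$, choose a rational frame of $E$, and write $x_l$ also for $f^*x_l\in\mathbb{K}$. In the induced frame of $F^*E$, each component of $\Psi(\sigma)$ has the form
\begin{equation}\label{local form}
P=\sum_{\beta\in\Lambda}g_\beta^p\prod_{l=1}^n(x_l+\xi_l)^{\beta_l}\ \in\ \mathbb{K}[\xi_1,\dots,\xi_n]/(\xi_1^p,\dots,\xi_n^p),
\end{equation}
where $g_\beta\in\mathbb{K}$ is the corresponding component of $\sigma_\beta$.

The products in \eqref{local form} are obtained from the monomial basis by a unitriangular change of basis, so they are linearly independent over $\mathbb{K}$. Hence $\Psi$ is injective. As $K$ is perfect, its image $\mathcal{S}$ is a $K$-vector space of dimension $\sum_\beta h^0(U,E\otimes L^{j_\beta})$.

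Let $\mathcal{S}_i\subset\mathcal{S}$ consist of the sections lying in the $i$-th step of the $I$-adic filtration. Taking leading terms gives injections
$$
\mathcal{S}_i/\mathcal{S}_{i+1}\hookrightarrow H^0\bigl(U,F^*E\otimes L^a\otimes T^i(f^*\Omega_X)\bigr).
$$
It remains to show that these leading terms take values in $F^*E\otimes L^a\otimes T^iN^*$. Since this is a subbundle, it is enough to check it at the generic point of $U$. For $i=0$ there is nothing to prove.

Let $D$ be a $K$-derivation of $\mathbb{K}$, acting on truncated polynomials through their coefficients. Then
$$
\nabla_D:=D-\sum_{l=1}^nD(x_l)\frac{\partial}{\partial\xi_l}
$$
is a derivation of $\mathbb{K}[\xi]/(\xi_1^p,\dots,\xi_n^p)$. It kills $p$-th powers and each $x_l+\xi_l$. So $\nabla_DP=0$ for $P$ as in \eqref{local form}. Suppose that $P=P_i+P_{i+1}+\cdots$, with $P_j$ homogeneous of degree $j$ in $\xi$. The part of degree $i-1$ of the equation $\nabla_DP=0$ is
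\begin{equation}\label{contraction}
\sum_{l=1}^nD(x_l)\frac{\partial P_i}{\partial\xi_l}=0.
\end{equation}

As $D$ varies, the vectors $(D(x_1),\dots,D(x_n))$ fill the image of $df$ at the generic point. This image has dimension $k$, and its annihilator is $N^*$. Choose a basis $\eta_1,\dots,\eta_k,\zeta_1,\dots,\zeta_c$ of the $\mathbb{K}$-span of the $\xi_l$, such that the $\zeta_j$ span $N^*$. Then \eqref{contraction} says that $\partial P_i/\partial\eta_j=0$ for $1\leq j\leq k$. All exponents in the truncated algebra are smaller than $p$, so $P_i$ involves only the $\zeta_j$. In other words $P_i\in T^iN^*$. Summing over $i$ concludes the proof.
\end{proof}

\begin{rem}
The map $f$ is only assumed to be an immersion at the generic point, and $X$ enters only through the vector bundle $f^*\mathcal{J}(\mathcal{O}_X(aH))$ on $U$. This is why the singularities of $V$ produce no error term in Theorem \ref{B}.
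\end{rem}

\subsection{Reduction modulo $p$. Proof of Theorem B\,(2)}
We return to the complex setting of Section \ref{normal sheaf}. Let $q:=\rk E$, and shrink $U$ so that $E$ is locally free on it. Fix $\varepsilon>0$ and a test curve as in Proposition \ref{test curves exist}. Since $H$ is very ample, there are sections $z_0,\dots,z_n$ such that the $z_l/z_0$ are local coordinates at some point of $f(U)$ where $z_0\neq0$. Finally, choose a basis of $H^0(U,E\otimes L^j)$ for each of the finitely many integers $j$ with $|j|\leq\rho$.

All these data, including the test curve with its conormal isomorphism and its two filtrations, are defined over a finitely generated subring $R\subset\mathbb{C}$. After enlarging $R$, the following hold on every geometric fibre over $\operatorname{Spec}R$:
\begin{itemize}
\item $X$ and $U$ are smooth and irreducible, and the hypotheses of Proposition \ref{key} on $f$, $N^*$ and the $z_l$ are satisfied;
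\item the test curve is a test curve of the same type $(b,d)$, along which $E$ and $N^*$ have the same weights as over $\mathbb{C}$;
\item each of the chosen bases remains linearly independent.
\end{itemize}
Indeed, smoothness, geometric irreducibility and finiteness spread out, and the degrees of line bundles are constant in a smooth projective family of curves. The conditions on $df$ and on the $z_l$, as well as linear independence, amount to the nonvanishing of finitely many determinants at finitely many points of $U$. We spread out these points and invert the determinants.

The ring $R$ has residue fields of arbitrarily large characteristic $p$. Let $K$ be the algebraic closure of one of them, with $p$ odd, and indicate reductions by a subscript $K$.

We first bound the left hand side of Proposition \ref{key} from below. For $\beta\in\Lambda$ we have $0\leq|\beta|\leq2a$, so $|j_\beta|\leq\rho$. The involution $\beta_l\mapsto p-1-\beta_l$ replaces $|\beta|$ by $2a-|\beta|$. It therefore preserves $\Lambda$ and changes the sign of $j_\beta$. Since $\Lambda$ has $p^n$ elements, Lemma \ref{convexity} gives
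\begin{equation}\label{lower}
p^n\,h^0(Y,E)\leq\sum_{\beta\in\Lambda}h^0(U,E\otimes L^{j_\beta})\leq\sum_{\beta\in\Lambda}h^0(U_K,E_K\otimes L_K^{j_\beta}).
\end{equation}

Next, the bundle $G:=F^*E_K\otimes L_K^a\otimes T^\bullet N_K^*$ has rank $qp^c$. By \eqref{weights} it has $q$ weights for each $m\in\{0,\dots,p-1\}^c$. As $a\leq p\rho$, each of these is at most
$$
p(e+\varepsilon+\rho)-(\lambda-\varepsilon)|m|.
$$
In particular, all weights are bounded above by a constant multiple of $p$. The constant in Lemma \ref{section bound} does not depend on $K$, so
\begin{equation}\label{upper}
h^0(U_K,G)\leq\frac{qd}{k!}\,p^k\sum_{m}\Bigl(e+\varepsilon+\rho-(\lambda-\varepsilon)\frac{|m|}{p}\Bigr)_+^k+O(p^{n-1}).
\end{equation}

Combine \eqref{lower}, Proposition \ref{key} and \eqref{upper}, and divide by $qp^n=qp^{k}p^c$. The right hand side becomes a Riemann sum, up to an error $O(1/p)$. Letting $p\to+\infty$, we find
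$$
\frac{h^0(Y,E)}{q}\leq\frac{d}{k!}\int_{[0,1]^c}\bigl(e+\varepsilon+\rho-(\lambda-\varepsilon)(t_1+\dots+t_c)\bigr)_+^k\,dt.
$$
Since $\varepsilon>0$ was arbitrary, Theorem \ref{B} is proved. \qed

\medskip

\section{Asymptotics for the mobility count}\label{proof A}

\subsection{Proof of Theorem C}
Consider the function
$$
\Phi(\lambda):=\frac{1}{k!}\int_{[0,1]^c}\bigl(\rho+\lambda(1-t_1-\dots-t_c)\bigr)_+^k\,dt.
$$
It is convex, because $x\mapsto x_+^k$ is convex. Suppose that $r\geq1$ has the property in Definition \ref{def gp}, and let $(d_i,r_i)$ be the admissible pairs given by Lemma \ref{components}.

For each $i$, Proposition \ref{interpolation} provides a subvariety of degree $d_i$, whose normal sheaf has minimal slope $\lambda_i\geq0$, and a semistable sheaf $Q_i$ of slope $\lambda_i$. Theorem \ref{B}\,(2), applied to $Q_i$, gives $r_i\leq d_i\Phi(\lambda_i)$. Theorem \ref{B}\,(1) gives $\lambda_i\leq(d_i/H^n)^{1/c}\leq s$. By convexity,
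$$
r=\sum_ir_i\leq\sum_id_i\Phi(\lambda_i)\leq d\max\{\Phi(0),\Phi(s)\}.
$$

We have $\Phi(0)=\rho^k/k!$. Extending the integral defining $\Phi(s)$ to $\mathbb{R}_+^c$ and using $d=s^cH^n$, we get
$$
d\,\Phi(s)\leq d\,\frac{(s+\rho)^n}{n!\,s^c}=\frac{H^n}{n!}(s+\rho)^n.
$$
This proves the first assertion. For the second, integrating one variable at a time gives the exact value
$$
d\,\Phi(s)=\frac{H^n}{n!}\sum_{i=0}^c(-1)^i\binom{c}{i}(s+\rho-is)_+^n.
$$
If $s\geq\rho$, only the terms $i=0,1$ survive, and the sum equals $(s+\rho)^n-c\rho^n$. \qed

\subsection{Proof of Theorem A}
We begin with (2). By Theorem \ref{Lehmann}, both sides are continuous in $(\alpha,B)$. They are homogeneous of degree $n$ in $\alpha$ and of degree $kn$ in $B$. We may therefore assume that $\alpha$ is a big integral class and that $B$ is an ample Cartier divisor.

Let $\sigma:X'\to X$ be a projective resolution of singularities. By Kodaira's lemma there is an effective $\mathbb{Q}$-divisor $D$ on $X'$ such that $A_\varepsilon:=\sigma^*B-\varepsilon D$ is ample for all rational $\varepsilon\in(0,1]$. If $V'\subset X'$ is a $k$-dimensional subvariety not contained in the support of $D$, then
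\begin{equation}\label{degree drop}
(\sigma^*B)^k\cdot V'-A_\varepsilon^k\cdot V'=\varepsilon\sum_{i=0}^{k-1}(\sigma^*B)^i\cdot A_\varepsilon^{k-1-i}\cdot D\cdot V'\geq0.
\end{equation}

Let $X^\circ\subset X$ be a dense open set, disjoint from $\sigma(\operatorname{Supp}D)$, over which $\sigma$ is an isomorphism. Let $Z$ be an effective cycle of class $m\alpha$ through $r$ points of $X^\circ$. Discard the components of $Z$ that miss $X^\circ$, and take the strict transform of the rest. The resulting cycle contains the preimages of the $r$ points. By \eqref{degree drop}, its degree with respect to $A_\varepsilon$ is at most $m\,B^k\cdot\alpha$. Choosing an integer $t>0$ such that $H:=tA_\varepsilon$ is very ample, we obtain
$$
\mc(m\alpha)\leq\gp_{X',H}\bigl(t^km\,B^k\cdot\alpha\bigr).
$$

We now apply Theorem \ref{C} and let $m\to+\infty$. The first term in the maximum is linear in $m$, hence negligible since $n/c>1$. Therefore
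$$
\mob(\alpha)\leq H^n\left(\frac{t^k\,B^k\cdot\alpha}{H^n}\right)^{n/c}=\frac{(B^k\cdot\alpha)^{n/c}}{(A_\varepsilon^n)^{k/c}}.
$$
Letting $\varepsilon\to0$ proves (2).

For (1), continuity and homogeneity allow us to assume that $B$ is very ample. Part (2) with $\alpha=B^c$ gives $\mob(B^c)\leq B^n$. Conversely, Lemma \ref{lower bound} gives
$$
\mob(B^c)\geq\lim_{s\to+\infty}\frac{h^0(X,sB)-c}{s^n/n!}=B^n.
$$
This concludes the proof of Theorem \ref{A}. \qed

\begin{proof}[Proof of Corollary \ref{cor main}]
By the definition of $\hvol$ and Theorem \ref{Lehmann} we have $B^n\leq\hvol(\alpha)\leq\mob(\alpha)$. Here $\alpha$ is big, because $B^c$ is big by Theorems \ref{A}\,(1) and \ref{Lehmann}. Since $B^k\cdot\alpha=B^n$, Theorem \ref{A}\,(2) gives $\mob(\alpha)\leq B^n$.

Now let $k=1$. By the Zariski decomposition of Lehmann and Xiao (\cite{LX16}, see also \cite[Section 2]{LX19}), every big curve class on a projective variety can be written $B^{n-1}+\gamma$, with $B$ big and nef, $\gamma$ pseudoeffective and $B\cdot\gamma=0$. On classes that are not big, both functions vanish.
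\end{proof}

\subsection{Sharpness of the bound}\label{sharpness}
Theorem \ref{C} also controls the error term.

\begin{cor}
In the situation of Theorem \ref{C}, we have
$$
\gp(d)=\frac{H^n}{n!}\left(\frac{d}{H^n}\right)^{n/c}+O\bigl(d^{(n-1)/c}\bigr)\qquad\text{as }d\to+\infty.
$$
If $X=\mathbb{P}^n$ and $H$ is a hyperplane, then for integers $s\to+\infty$,
$$
\gp(s^c)=\binom{s+n}{n}+O(s^{n-2}).
$$
\end{cor}

\begin{proof}
Let $s=(d/H^n)^{1/c}$. For large $d$, Lemma \ref{lower bound} and Theorem \ref{C} give
$$
h^0(X,\lfloor s\rfloor H)-c\leq\gp(d)\leq\frac{H^n}{n!}(s+\rho)^n.
$$
Both sides equal $H^ns^n/n!+O(s^{n-1})$. For the second assertion, note that the numbers $1,\dots,n$ have mean $\rho$, so that $(s+1)\cdots(s+n)=(s+\rho)^n+O(s^{n-2})$.
\end{proof}

\begin{ex}
For curves in $\mathbb{P}^3$ we have $c=\rho=2$. Since $(s+2)^3-16=12s^2+(s-2)^3$, Theorem \ref{C} becomes
$$
\gp(d)\leq2d+\frac{(\sqrt d-2)^3}{6}\qquad\text{for all }d\geq4.
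$$
If $d=s^2$ with $s\geq2$ an integer, this and Lemma \ref{lower bound} give
$$
\binom{s+3}{3}-2\ \leq\ \gp(s^2)\ \leq\ \binom{s+3}{3}-2+\frac{s-2}{6}.
$$
In particular, complete intersections of two surfaces of degree $s$ are exactly optimal for $2\leq s\leq7$. The largest numbers of general points on curves of degree $4$, $9$, $16$, $25$, $36$ and $49$ are thus $8$, $18$, $33$, $54$, $82$ and $118$.
\end{ex}

\end{document}
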